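\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\e}{{\bf e}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Her}{{\rm Her}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ord}{{\rm ord}}
\newcommand{\av}{{\rm av}}
\newcommand{\len}{{\rm len}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}

\begin{document}

\title{On the period of the Ikeda lift for $U(m,m)$ over a subdomain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be an imaginary quadratic field, and let $I_m(f)$ be the Hermitian Ikeda lift of degree $m\ge 2$ and weight $\kappa$ of a primitive form $f$. Katsurada expressed the period $\langle I_m(f),I_m(f)\rangle$ by adjoint $L$-values. We insert an arbitrary bounded Lipschitz function $\varphi$ in the period integral. We prove unconditionally that the result is the same product of $L$-values times the mean of $\varphi$, with an error which saves a power of $\kappa$ and vanishes for constant $\varphi$. For $m\ge3$ the corresponding formula holds uniformly on the whole space spanned by the lifts. For $m=2$ it holds for combinations of at most $\kappa^{1-\theta}$ lifts, for any $\theta>0$, and it fails on the whole space.
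\end{abstract}

\maketitle

\section{Introduction}

The period of a lift can often be written in terms of $L$-values of the form that is lifted. Ikeda conjectured such formulas for his lifts. They were proved by Katsurada and Kawamura \cite{KKa} in the Siegel case, and by Katsurada \cite{K1}, \cite{K2} in the Hermitian case. The Hermitian lift has since been constructed over CM fields by Yamana \cite{Ya} and Takeda \cite{Ta}, and Higashitani \cite{Hi} has computed the period of Yamana's lift in level one. These formulas concern the integral over the whole modular variety. In this paper we show that Katsurada's formula also gives the integral over any part of it.

Let $I_m(f)$ be the Hermitian Ikeda lift of degree $m\ge2$ and weight $\kappa$, and let $\langle\ ,\ \rangle_\varphi$ be the Petersson product with a function $\varphi$ inserted in the integral. Our main result (Theorem 2.1) is roughly the following.

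\medskip
{\it Up to the elementary factor in Katsurada's formula, $\langle I_m(f),I_m(f)\rangle_\varphi$ equals
$$\bigl(\text{\rm mean of }\varphi+O(\|\varphi\|_*\kappa^{-\delta})\bigr)\,L(1,f,\Ad)\prod_{i=2}^mL(i,f,\Ad,\chi^{i-1})L(i,\chi^i),$$
where $\delta=\delta(m)>0$ and $\|\varphi\|_*$ is a Lipschitz seminorm. If $m\ge3$, then $\langle F,F\rangle_\varphi/\langle F,F\rangle$ is equally close to the mean of $\varphi$ for every non-zero linear combination $F$ of lifts.}
\medskip

For $\varphi=1$ the error is zero and this is \cite[Theorem 2.1]{K1}, which we use and do not reprove. The condition $m\ge3$ is sharp (Theorem 2.2). Our exponent $\delta$ is small, and we do not determine the best one.

The theorem says that the mass of the lifts is equidistributed. For $m=1$ this is due to Holowinsky and Soundararajan \cite{HS}, for eigenforms and with a logarithmic rate. In higher degree the question was raised by Cogdell and Luo \cite{CL} for Siegel modular forms. Liu \cite{Li} and Katsurada and Kim \cite{KKi} tested the mass of Siegel Ikeda lifts against degenerate Eisenstein series. The closest result known to us is that of J\"a\"asaari, Lester and Saha \cite{JLS}, who proved equidistribution for Saito--Kurokawa eigenforms under the generalized Riemann hypothesis. See also \cite{FS} for lifts to hyperbolic $4$-space.

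We use neither a triple product formula nor subconvexity. Our method rests on a symmetry of the Hermitian lift: the theta components of its $N$-th Fourier--Jacobi coefficient are invariant under the elements of norm one modulo $N$. In Section 3 we deduce bounds for the Fourier coefficients from Katsurada's computation of the Rankin--Selberg series. In Section 4 we express the derivative of the mass in one direction by correlations between the theta components of indices $N$ and $N+h$. In Section 5 we show that the symmetries modulo $N$ and modulo $N+h$ force these correlations to be small. Here we combine amplification (cf.\ \cite{DFI}) with the fourth moment argument of Kurlberg and Rudnick \cite{KR} for the quantum cat map. As in Kelmer's work \cite{Ke}, isotropic directions are an obstruction, and we treat them by modularity and a non-concentration estimate. In Section 6 we pass from one direction to the whole group and prove the theorems.

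\bigskip
{\bf Notation.} We fix $K={\bf Q}(\sqrt{-D})$ of discriminant $-D$, with ring of integers $\OO$, different ${\mathfrak d}=\sqrt{-D}\,\OO$ and Kronecker character $\chi$. The symbol $\chi^i$ means $1$ for even $i$ and $\chi$ for odd $i$. We put $\OO_p=\OO\otimes{\bf Z}_p$, $X^*={}^t\overline X$, $T[X]=X^*TX$ and $\e(x)=\exp(2\pi\sqrt{-1}x)$. We write $|X|$ for the operator norm, and $\Her_m$ for Hermitian matrices of degree $m$.

The letters $A$ and $c$ denote large and small positive constants depending only on $m$, not always the same. Implied constants may depend on $K$, $m$, an arbitrary $\varepsilon>0$, and the number $\theta$ below. The parameters $E,H,P,R$ are assumed to exceed a constant depending on $K$ and $m$.

\section{Period of the Ikeda lift over a subdomain}

Let $m=2n$ or $2n+1$ with $n\ge1$. Let ${\mathfrak H}_m$ be the set of $Z=X+\sqrt{-1}Y$ with $X,Y\in\Her_m({\bf C})$ and $Y>0$. It carries the measure $d\mu=(\det Y)^{-2m}dXdY$ and an invariant Riemannian distance. Let $\varGamma=U(m,m)({\bf Q})\cap GL_{2m}(\OO)$ be the Hermitian modular group, and put ${\mathcal X}=\varGamma\backslash{\mathfrak H}_m$. For cusp forms $F,G$ of weight $\kappa$ and a function $\varphi$ on ${\mathcal X}$ put
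$$\langle F,G\rangle_\varphi=\int_{\mathcal X}\varphi F\overline G(\det Y)^\kappa d\mu,\qquad \av(\varphi)=\frac1{\mu({\mathcal X})}\int_{\mathcal X}\varphi\,d\mu,$$
$$\|\varphi\|_*=\sup_{Z\ne Z'}\frac{|\varphi(Z)-\varphi(Z')|}{\min(1,{\rm dist}(Z,Z'))}.$$
We write $\langle F,G\rangle=\langle F,G\rangle_1$ and $\|F\|^2=\langle F,F\rangle$.

Let $\Lambda$ be the lattice of $T\in\Her_m(K)$ with diagonal entries in ${\bf Z}$ and other entries in ${\mathfrak d}^{-1}$, and let $\Lambda^+$ be its positive definite part. For $T\in\Lambda^+$ put $\gamma(T)=(-D)^n\det T\in{\bf Z}$. The local Siegel series of $T$ is $F_p(T,p^{-s})\prod_{i=0}^{m-1}(1-\chi^i(p)p^{i-s})$, where $F_p$ is a polynomial of degree $\ord_p\gamma(T)$ with constant term $1$. Put
$$\widetilde F_p(T,X)=X^{-\ord_p\gamma(T)}F_p(T,p^{-m}X^2).$$
This depends only on the $GL_m(\OO_p)$-class of $T$, and satisfies
\begin{equation}\label{fe}
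\widetilde F_p(T,X^{-1})=(-D,\gamma(T))_p^{m-1}\widetilde F_p(T,X),
\end{equation}
where $(\ ,\ )_p$ is the Hilbert symbol (cf.\ \cite{Ik}, \cite[Section 2]{K1}). For a family $\alpha=(\alpha_p)$ of complex numbers of modulus one, put $\lambda(T,\alpha)=\prod_p\widetilde F_p(T,\alpha_p^{-1})$.

For $k\ge1$ put $\kappa=2k+2n$ and $l=\kappa-m+1$. Let ${\mathcal N}_k$ be the set of primitive forms in ${\mathfrak S}_l(\varGamma_0(D),\chi)$ if $m$ is even, and in ${\mathfrak S}_l(SL_2({\bf Z}))$ if $m$ is odd. Write $f\in{\mathcal N}_k$ as $\sum_N N^{(l-1)/2}b_f(N)\e(Nz)$, and choose $\alpha_f=(\alpha_p)$ with $b_f(p)=\alpha_p+\chi^{m-1}(p)\alpha_p^{-1}$. By Deligne's theorem and the theory of newforms, $|\alpha_p|=1$. Put $\lambda_f(T)=\lambda(T,\alpha_f)$. Ikeda \cite{Ik} proved that
$$I_m(f)(Z)=\sum_{T\in\Lambda^+}|\gamma(T)|^{(\kappa-m)/2}\lambda_f(T)\e(\tr\, TZ)$$
belongs to ${\mathfrak S}_\kappa(\varGamma,\det^{-\kappa/2})$. We denote by ${\mathcal M}_\kappa$ the span of these lifts.

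Define $L(s,f,\Ad,\chi^i)$ as
$$\prod_p\{(1-\alpha_p^2\chi^{m-1+i}(p)p^{-s})(1-\alpha_p^{-2}\chi^{m-1+i}(p)p^{-s})(1-\chi^i(p)p^{-s})\}^{-1}.$$
Let $Q$ be a set of primes dividing $D$, and let $\chi_Q$ be the $Q$-part of $\chi$. Let $f_Q$ be the primitive form attached to $f\otimes\chi_Q$, and put $\eta_n(f)=\sum_{f_Q=f}\chi_Q((-1)^n)$. With $\Gamma_{\bf C}(s)=2(2\pi)^{-s}\Gamma(s)$, put
$$\Pi_m(f)=C_m\prod_{i=1}^m\Gamma_{\bf C}(i)\Gamma_{\bf C}(i+l-1)L(i,f,\Ad,\chi^{i-1})\prod_{i=2}^m\Gamma_{\bf C}(i)L(i,\chi^i),$$
where
\begin{align*}
C_{2n}&=2^{-4nk-4n^2-4n+2}D^{2nk+5n^2-3n/2-1/2}\eta_n(f),\\
C_{2n+1}&=2^{-2(2n+1)k-4n^2-6n}D^{2nk+5n^2+5n/2}.
\end{align*}
Katsurada's theorem \cite[Theorem 2.1]{K1} is the identity
\begin{equation}\label{kat}
\langle I_m(f),I_m(f)\rangle=\Pi_m(f).
\end{equation}
We can now state our main result.

\begin{stmt}{Theorem 2.1}
For every $m\ge2$ there is $\delta=\delta(m)>0$ such that the following hold for all $k$ and all $\varphi$ with $\|\varphi\|_*<\infty$.

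{\rm(1)} For every $f\in{\mathcal N}_k$,
$$\langle I_m(f),I_m(f)\rangle_\varphi=\bigl(\av(\varphi)+O(\|\varphi\|_*\kappa^{-\delta})\bigr)\Pi_m(f).$$

{\rm(2)} Let $m\ge3$. For all $F,G\in{\mathcal M}_\kappa$,
$$\langle F,G\rangle_\varphi=\av(\varphi)\langle F,G\rangle+O(\|\varphi\|_*\kappa^{-\delta}\|F\|\|G\|).$$

{\rm(3)} Let $m=2$ and $0<\theta\le1$. If $F$ is a linear combination of at most $\kappa^{1-\theta}$ lifts, then
$$\langle F,F\rangle_\varphi=\bigl(\av(\varphi)+O(\|\varphi\|_*\kappa^{-\theta\delta})\bigr)\langle F,F\rangle.$$
\end{stmt}

We have $\dim{\mathcal M}_\kappa\ll\kappa$. Hence the next theorem shows that the condition $m\ge 3$ in (2) is necessary, and that the range of exponents in (3) is best possible.

\begin{stmt}{Theorem 2.2}
Let $m=2$. There are a real function $\varphi$ with $\|\varphi\|_*<\infty$ and, for all large $k$, forms $F_\kappa\in{\mathcal M}_\kappa$ of norm one, such that $\liminf\langle F_\kappa,F_\kappa\rangle_\varphi>\av(\varphi)$.
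\end{stmt}

Approximating a characteristic function from above and below in Theorem 2.1 (1), we obtain:

\begin{stmt}{Theorem 2.3}
Let ${\mathcal B}\subset{\mathcal X}$ be a Borel set with $\mu(\partial{\mathcal B})=0$. As $k\to\infty$ we have, uniformly in $f\in{\mathcal N}_k$,
$$\int_{\mathcal B}|I_m(f)|^2(\det Y)^\kappa d\mu=\Bigl(\frac{\mu({\mathcal B})}{\mu({\mathcal X})}+o(1)\Bigr)\Pi_m(f).$$
\end{stmt}

Theorem 2.1 is trivial for bounded $\kappa$, so from now on $\kappa$ is large.

\section{Consequences of the Rankin--Selberg convolution}

Let $e^*(T)$ be the order of the stabilizer of $T$ in $SL_m(\OO)$. It is bounded in terms of $m$. We need Katsurada's local computation in the following form.

\begin{stmt}{Proposition 3.1}
There is a constant $C>0$ such that, for all families $\alpha,\alpha'$ of modulus one and all $N\ge1$,
$$\sum_{\substack{T\in\Lambda^+/SL_m(\OO)\\|\gamma(T)|=N}}\frac{\lambda(T,\alpha)\overline{\lambda(T,\alpha')}}{e^*(T)}=CN^{m-1}\prod_{p\mid ND}\ell_p(N;\alpha_p,\alpha'_p).$$
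With $v=\ord_pN$, the factor $\ell_p$ is $O((v+1)^{4m})$. It depends on $N$ only through $v$ if $p\nmid D$, and only through $v$ and $(-D,N)_p$ if $p\mid D$. If $p\nmid D$ and $v=1$, then
$$\ell_p=(\alpha_p+\chi^{m-1}(p)\alpha_p^{-1})\overline{(\alpha'_p+\chi^{m-1}(p)\alpha_p'^{-1})}+O(p^{-1}).$$
\end{stmt}

\begin{proof}
The factorization is \cite[Theorem 4.1]{K1}. Its proof is an application of the mass formula, and is valid for arbitrary $\alpha,\alpha'$. The factor $\ell_p$ is $p^v\lambda_{m,p}$ in the notation used there, divided by its value at $v=0$ when $p\nmid D$. The generating series of $\lambda_{m,p}$ in $t$ is given in \cite[Proposition 5.5.1, Theorems 5.5.2--5.5.4]{K1}. Up to a monomial, it is a combination of at most two quotients. Each denominator has at most $4m$ factors $1-zp^{-j}t$ with $|z|=1$ and $j\ge1$. Each numerator has at most $m$ factors $1\pm p^{-j}t^2$ with $j\ge2$. The assertions follow by expanding these formulas.
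\end{proof}

\begin{stmt}{Lemma 3.2}
Let $f,g\in{\mathcal N}_k$. If $g=f_Q$ for some $Q$, then $I_m(g)=\pm I_m(f)$. Otherwise $\langle I_m(f),I_m(g)\rangle=0$.
\end{stmt}

\begin{proof}
Let $g=f_Q$. If $m$ is odd, then $Q$ is empty. If $m$ is even, $g$ has the parameters $\chi_Q(p)\alpha_p$ for $p\notin Q$ and $\chi_Q'(p)\alpha_p^{-1}$ for $p\in Q$, where $\chi=\chi_Q\chi_Q'$. Let $d_Q$ be the discriminant of $\chi_Q$. By \eqref{fe}, $\lambda_g(T)$ is $\lambda_f(T)$ times $\prod_p(d_Q,\gamma(T))_p=\chi_Q((-1)^n)$.

By \cite[Proposition 3.1]{K1} and polarization, $\langle I_m(f),I_m(g)\rangle$ is a multiple of the residue at $s=1$ of $\sum_NN^{-s}\prod_p\ell_p$, formed with $\alpha_f$ and $\alpha_g$. Expand the factors at $p\mid D$ in terms of $1$ and $(-D,N)_p$. The series becomes a sum over $Q$ of Euler products. By Proposition 3.1, each is the Rankin--Selberg $L$-function of $f_Q$ and $\overline g$ times a function holomorphic for ${\rm Re}(s)>1/2$. It is regular at $s=1$ unless $g=f_Q$.
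\end{proof}

Choose ${\mathcal N}'_k\subset{\mathcal N}_k$ whose lifts form an orthogonal basis of ${\mathcal M}_\kappa$. From now on let
$$F=\sum_{f\in{\mathcal N}'_k}z_f\frac{I_m(f)}{\|I_m(f)\|}=\sum_Ta_F(T)\e(\tr\,TZ),\qquad\sum_f|z_f|^2=1.$$
Let $\len(F)\ll\kappa$ be the number of non-zero $z_f$. Put $d\mu_F=|F|^2(\det Y)^\kappa d\mu$, regarded as a measure on ${\mathfrak H}_m$ or on ${\mathcal X}$. We call
$$\mm(T)=|a_F(T)|^2\int_{Y>0}e^{-4\pi\tr\,TY}(\det Y)^{\kappa-2m}dY$$
the mass of $T$, and denote by ${\bf P}_T$ the probability measure in $Y$ proportional to the integrand. If ${\mathcal C}$ is a fundamental parallelepiped of $\Her_m(\OO)$, Parseval's identity gives
\begin{equation}\label{pars}
\mu_F(\{X\in{\mathcal C},\ Y\in{\mathcal Y}\})={\rm vol}({\mathcal C})\sum_T\mm(T){\bf P}_T({\mathcal Y})
\end{equation}
for every Borel set ${\mathcal Y}$. The same holds for every subseries of $F$.

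Put $\Gamma_m(s)=\pi^{m(m-1)/2}\prod_{i=0}^{m-1}\Gamma(s-i)$, so that
\begin{equation}\label{gam}
\int_{Y>0}e^{-\tr\,TY}(\det Y)^{s-m}dY=\Gamma_m(s)(\det T)^{-s}.
\end{equation}
For $f\in{\mathcal N}_k'$, formula \eqref{kat} gives $\|I_m(f)\|^2\asymp(4\pi)^{-m\kappa}D^{n\kappa}\Gamma_m(\kappa)L(1,f,\Ad)$. Hence
\begin{equation}\label{mass}
\mm(T)=\kappa^{-m^2}\Bigl|\sum_fz_f\rho_f\lambda_f(T)\Bigr|^2,\qquad\rho_f>0,\quad\rho_f^2\asymp L(1,f,\Ad)^{-1}.
\end{equation}

\begin{stmt}{Lemma 3.3}
We have $\mm(T)\ll\len(F)\kappa^{-m^2+\varepsilon}(\det T)^{m-1+\varepsilon}$ and
$$\sum_{\substack{T\in\Lambda^+/SL_m(\OO)\\\det T\le x}}\mm(T)\ll\kappa^{-m^2}x^{m-1+\varepsilon}(x+\kappa x^{1/2}).$$
\end{stmt}

\begin{proof}
The first bound follows from \eqref{mass}, Proposition 3.1 and the bound $L(1,f,\Ad)\gg\kappa^{-\varepsilon}$ of Hoffstein and Lockhart \cite{HL}.

For the second we use the well known inequality
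\begin{equation}\label{ls}
\sum_{N\le x}\Bigl|\sum_fZ_fb_f(N)\Bigr|^2\ll(x+\kappa)\sum_f|Z_f|^2L(1,f,\Ad)\qquad(Z_f\in{\bf C}).
\end{equation}
It is obtained by integrating $|\sum Z_ff|^2y^{l-2}$ over the strip of width one above $y=l/(8\pi x)$. This strip covers the modular curve $O(1+x/l)$ times, and $\langle f,f\rangle$ is a constant multiple of $(4\pi)^{-l}\Gamma(l)L(1,f,\Ad)$.

Write $N=|\gamma(T)|=tN_1$, where $N_1$ is the product of the primes $p\nmid D$ with $\ord_pN=1$. Put $\alpha(a)=\prod_p\alpha_p^{\ord_pa}$. Then
\begin{equation}\label{mon}
\lambda(T,\alpha)=\prod_{p\mid N_1}(\alpha_p+\chi^{m-1}(p)\alpha_p^{-1})\sum_{a\mid t}c(T,a)\frac{\alpha(a)}{\alpha(t/a)}
\end{equation}
with $c(T,a)$ independent of $\alpha$ and $c(T,t)=1$. Integrate the identity of Proposition 3.1, with $\alpha'=\alpha$, over all $\alpha$. We find that $\sum_T\sum_a|c(T,a)|^2\ll N^{m-1+\varepsilon}$, where $T$ runs over the classes with $|\gamma(T)|=N$. By the Cauchy--Schwarz inequality,
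$$\kappa^{m^2}\mm(T)\le\sum_{a\mid t}|c(T,a)|^2\cdot\sum_{a\mid t}\Bigl|\sum_fz_f\rho_f\frac{\alpha_f(a)}{\alpha_f(t/a)}b_f(N_1)\Bigr|^2.$$
We sum first over $T$, and then over $N_1$ by \eqref{ls}. The result is $O(x^{m-1+\varepsilon}\sum_{t\ll x}(x/t+\kappa))$. Each $t$ is a squarefull number times a divisor of $D$, so $O(x^{1/2})$ values occur. This proves the lemma.
\end{proof}

Put
$${\mathcal Y}_R=\{Y\mid R^{-1}1_m\le Y\le R1_m\},\qquad{\mathcal T}_R=\Lambda\cap\kappa{\mathcal Y}_R,$$
and let $\Omega_R$ be the set of $Z$ with $|X|\le R$ and $Y\in{\mathcal Y}_R$. Put ${\bf i}=\sqrt{-1}\,1_m$. The element $g_Z=\smat{Y^{1/2}}{XY^{-1/2}}{0}{Y^{-1/2}}$ of $SU(m,m)({\bf R})$ sends ${\bf i}$ to $Z$, and $|g_Z^{\pm1}|\le R^A$ on $\Omega_R$. Hence at most $R^A$ translates of $\Omega_R$ under $\varGamma$ meet $\Omega_R$, and $\mu_F(\Omega_R)\le R^A$.

\begin{stmt}{Lemma 3.4}
We have
$$\sum_{T\in{\mathcal T}_R}\mm(T)\ll R^A,\qquad\sum_{T\notin{\mathcal T}_{30R}}\mm(T){\bf P}_T({\mathcal Y}_R)\ll R^A\kappa^{-2}.$$
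\end{stmt}

\begin{proof}
Put $V=4\pi T^{1/2}YT^{1/2}$. By \eqref{gam}, under ${\bf P}_T$ the variable $V[z]$ has the gamma distribution of parameter $\kappa-m$ for each unit vector $z$, and $\tr\,V$ has that of parameter $m(\kappa-m)$. So $V/\kappa\to1_m$ in probability, uniformly in $T$, and $\kappa/2\le V\le2\kappa$ outside an event of probability $O(e^{-c\kappa})$. When these inequalities hold, $T\in{\mathcal T}_R$ implies $Y\in{\mathcal Y}_{30R}$, and $Y\in{\mathcal Y}_R$ implies $T\in{\mathcal T}_{30R}$.

The first bound now follows from \eqref{pars}. In the second sum ${\bf P}_T({\mathcal Y}_R)\ll e^{-c\kappa}$. Since $\tr\,V\ge4\pi\tr\,T/R$ on ${\mathcal Y}_R$, we also have ${\bf P}_T({\mathcal Y}_R)\le e^{-\tr\,T/R}$ when $\tr\,T\ge m\kappa R$. We conclude by the first bound of Lemma 3.3.
\end{proof}

Let ${\mathcal X}(H)$ be the image in ${\mathcal X}$ of the set $\det Y>H$.

\begin{stmt}{Proposition 3.5}
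The complement of ${\mathcal X}(H)$ lies in the image of $\Omega_{H^2}$. Moreover $\mu({\mathcal X}(H))\ll H^{-1}$ and $\mu_F({\mathcal X}(H))\ll\kappa^\varepsilon H^{-1}$.
\end{stmt}

\begin{proof}
Let ${\mathcal G}=U(m,m)$, let ${\mathcal P}$ be its Siegel parabolic subgroup, and let ${\mathcal K}_0$ be the group of integral points of ${\mathcal G}({\bf A}_f)$. By the Iwasawa decomposition, ${\mathcal G}({\bf A}_f)=\bigcup_i{\mathcal P}({\bf Q})\gamma_i{\mathcal K}_0$, where the $\gamma_i$ lie in the Levi subgroup and represent the ideal classes of $K$. They belong to distinct double cosets in ${\mathcal G}({\bf Q})\backslash{\mathcal G}({\bf A}_f)/{\mathcal K}_0$ (cf.\ \cite[Section 2]{K1}). Hence ${\mathcal G}({\bf Q})=\varGamma{\mathcal P}({\bf Q})$. By reduction theory, finitely many ${\mathcal P}({\bf Q})$-translates of a Siegel set cover ${\mathcal X}$. On them $|X|\ll1$ and $Y\gg1_m$, which gives the first assertion.

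The quotient of the set $\det Y>H$ by $SL_m(\OO)\ltimes\Her_m(\OO)$ covers ${\mathcal X}(H)$. Its volume is a constant times $H^{-m}$, and its $\mu_F$-measure is
$$\ll\sum_{T\in\Lambda^+/SL_m(\OO)}\mm(T){\bf P}_T(\det Y>H).$$
Put $x=\kappa^m/H$. By \eqref{gam} and Markov's inequality, ${\bf P}_T(\det Y>H)\ll\min(1,(x/\det T)^{m+1})$. Summing dyadically by Lemma 3.3, we obtain the bound $\kappa^\varepsilon(H^{-m}+\kappa^{1-m/2}H^{1/2-m})$. This suffices since $m\ge2$.
\end{proof}

\section{Reduction to computations on finite modules}

Put $r=m-1$ and $(u,v)=2{\rm Re}(u^*v)$ for $u,v\in{\bf C}^r$. The lattice dual to $\OO^r$ is $L={\mathfrak d}^{-1}\OO^r$. For $N\ge1$ put ${\mathcal D}_N=L/N\OO^r$. Norms and inner products of functions on ${\mathcal D}_N$ refer to the counting measure. The compact group
$${\mathcal U}=\Bigl\{\omega\in\prod_p\OO_p\Bigm|\omega\overline\omega=1\Bigr\}$$
acts on ${\mathcal D}_N$. We write the elements of $\Lambda^+$ as
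$$T(N,b,B)=\begin{pmatrix}B+bb^*/N&b\\b^*&N\end{pmatrix},\qquad b\in L,\quad B\in\Her_r(K).$$

\begin{stmt}{Lemma 4.1}
Let $T=T(N,b,B)\in\Lambda^+$, and let $b'\in L$ be in the ${\mathcal U}$-orbit of $b$ in ${\mathcal D}_N$. Then $T'=T(N,b',B)$ lies in $\Lambda^+$, $a_F(T')=a_F(T)$ and $\mm(T')=\mm(T)$.
\end{stmt}

\begin{proof}
Write $b'=\omega b+Nz$ with $z\in\prod_p\OO_p^r$. Then $T'=T\bigl[\smat{1_r}{0}{\omega z^*}{\omega}\bigr]$. Thus $T$ and $T'$ have the same determinant and are equivalent over every $\OO_p$.
\end{proof}

We use the coordinates
$$X=\begin{pmatrix}x&u\\u^*&t\end{pmatrix},\qquad Y=\begin{pmatrix}y&yv\\v^*y&y[v]+s\end{pmatrix},\qquad\tau=x+\sqrt{-1}y\in{\mathfrak H}_r.$$
Put $w=(\tau,s)$ and $dw=(\det y)^{-2r}dx\,dy\,ds$. Let $\Delta_R$ be the set of $w$ with $|x|\le R$, $R^{-1}1_r\le y\le R1_r$ and $R^{-1}\le s\le R$. If $Z\in\Omega_R$, then $w\in\Delta_R$ and $|v|\le R^2$. The normalized theta components of $F$ are
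$$g_{N,w}(b)=N^{-r/2}e^{-2\pi Ns}s^{\kappa/2-m}(\det y)^{(\kappa-1)/2}\sum_Ba_F(T(N,b,B))\e(\tr\,B\tau).$$
By Lemma 4.1, $g_{N,w}$ is a ${\mathcal U}$-invariant function on ${\mathcal D}_N$. We have $\det Y=s\det y$, $dY=(\det y)^2dy\,dv\,ds$ and $\tr\,TY=\tr\,By+Ny[v+b/N]+Ns$. Hence the density of $\mu_F$ with respect to $du\,dv\,dt\,dw$ is
\begin{equation}\label{dens}
\det y\,\Bigl|\sum_{N\ge1}N^{r/2}\e(Nt)\sum_{b\in L}g_{N,w}(b)\,\e\bigl(x[b]/N+(b,u)\bigr)e^{-2\pi Ny[v+b/N]}\Bigr|^2.
\end{equation}

\begin{stmt}{Lemma 4.2}
Let ${\mathcal E}$ be a set of pairs $(N,b)$ with $b\in{\mathcal D}_N$. Then
$$\sum_{(N,b)\in{\mathcal E}}\int_{\Delta_R}|g_{N,w}(b)|^2dw\ll R^A\Bigl(\kappa^{-2}+\sum_{\substack{T=T(N,b,B)\in{\mathcal T}_{R^A}\\(N,b)\in{\mathcal E}}}\mm(T)\Bigr).$$
In particular $\sum_N\int_{\Delta_R}\|g_{N,w}\|^2dw\ll R^A$, and the $N$ outside $[\kappa R^{-A},\kappa R^A]$ contribute $O(R^A\kappa^{-2})$.
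\end{stmt}

\begin{proof}
Keep only the terms of ${\mathcal E}$ in \eqref{dens}. Integrate over $w\in\Delta_R$, over $0\le t\le1$, and over $u,v$ in a fundamental parallelepiped of $\OO^r$. The result is a positive constant times the left-hand side. The domain lies in $\Omega_{R^A}$, so we can apply \eqref{pars} and Lemma 3.4.
\end{proof}

For $\xi=\binom\zeta\eta\in L^2$ and a function $g$ on ${\mathcal D}_N$, put
$$(U(\xi)g)(a)=g(a+\eta)\e((\zeta,a)/N),\qquad{\mathcal A}(g,\xi)=\langle U(\xi)g,g\rangle.$$
The operator $U(\xi)$ is unitary and depends only on the class of $\xi$ in ${\mathcal D}_N^2$. Let ${\mathcal A}^*(g,\xi)$ be the maximum of $|{\mathcal A}(g,\alpha\xi)|$ over the $\alpha\in\OO$ prime to $ND$. It is at most $\|g\|^2$.

\begin{stmt}{Lemma 4.3}
Let $S\in Sp_{2r}({\bf Z})$, and put $Sw=(S\langle\tau\rangle,s)$. Then ${\mathcal A}^*(g_{N,Sw},S\xi)={\mathcal A}^*(g_{N,w},\xi)$.
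\end{stmt}

\begin{proof}
Put $u'=u-xv$. The off-diagonal blocks of $Z$ are $\tau v+u'$ and $v^*\tau+u'^*$. So the standard image of $S$ in $\varGamma$ sends $w$ to $Sw$ and $\binom v{u'}$ to ${}^tS^{-1}\binom v{u'}$, and it translates $t$ by a function of the other variables. The function \eqref{dens} equals $s^{-2m}|F|^2(\det Y)^\kappa$, hence is invariant. Averaging over $t$, and separating the indices $N$ by their dependence on $s$, we see that
$$N^r\det y\,\Bigl|\sum_{b\in L}g_{N,w}(b)\,\e\bigl(N\tau[v+b/N]+(b,u')\bigr)\Bigr|^2$$
is invariant. This function is $\OO^r$-periodic in $v$ and $u'$. Its Fourier coefficient at $\e((\zeta,v)+(\eta,u'))$ is a constant times
$${\mathcal A}(g_{N,w},\xi)\,N^r\det y\int_{{\bf C}^r}\e(N\tau[v+\eta/N])\overline{\e(N\tau[v])}\,\e(-(\zeta,v))\,dv.$$
The modulus of this is $4^{-r}|{\mathcal A}(g_{N,w},\xi)|\exp(-\pi(y[\eta]+y^{-1}[\zeta-x\eta])/N)$. Now $y[\eta]+y^{-1}[\zeta-x\eta]=|g_\tau^{-1}\xi|^2$ is invariant under $(\tau,\xi)\mapsto(S\langle\tau\rangle,S\xi)$. Hence so is $|{\mathcal A}(g_{N,w},\xi)|$. Finally, $S$ commutes with multiplication by $\alpha$.
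\end{proof}

Put $J=4r+1$. For a Schwartz function $W$ on ${\bf C}^r$ put
$${\mathcal S}(W)=\max_{|\nu|\le J}\sup_\beta(1+|\beta|)^{2J}|\partial^\nu W(\beta)|.$$
For functions $g$ on ${\mathcal D}_N$ and $g'$ on ${\mathcal D}_{N'}$, and for $\sigma\in L$, put
$$\Sigma(g,g';\sigma,W)=\sum_{b\in L}g(b)\overline{g'(b+\sigma)}W(b/N).$$
Let $\|\psi\|_j$ be the $C^j$-norm of a function on ${\mathfrak H}_m$ in the entries of $X$ and $Y$.

\begin{stmt}{Proposition 4.4}
Let $\psi$ be smooth with support in $\Omega_R$. Then
$$\int_{{\mathfrak H}_m}\frac{\partial\psi}{\partial t}d\mu_F=\sum_{h\ne0}\sum_{\sigma\in L}\ \sum_{N>\max(0,-h)}\int_{\Delta_R}\Sigma(g_{N,w},g_{N+h,w};\sigma,W)\,dw,$$
where $W$ depends on $N,h,\sigma,w$, and for every integer $j\ge0$
$${\mathcal S}(W)\ll_jR^A\|\psi\|_{A+j}(|h|+|\sigma|)^{-j}.$$
\end{stmt}

\begin{proof}
Expand the square in \eqref{dens}, with indices $(N,b)$ and $(N',b+\sigma)$, where $N'=N+h$. The integral over $u$ and $t$ gives
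$$\Psi(v)=\iint\frac{\partial\psi}{\partial t}\,\e(-ht-(\sigma,u))\,du\,dt,$$
which vanishes for $h=0$. Completing the square in $v$, we get the formula with
\begin{align*}
W(\beta)={}&\e\Bigl(\frac{Nhx[\beta]-N(\sigma,x\beta)-x[\sigma]}{N'}\Bigr)\exp\Bigl(-\frac{2\pi Ny[h\beta-\sigma]}{N'(N+N')}\Bigr)\\
&\times\int_{{\bf C}^r}\Psi\Bigl(v-\frac{2N\beta+\sigma}{N+N'}\Bigr)(NN')^{r/2}\det y\;e^{-2\pi(N+N')y[v]}dv.
\end{align*}
Put $M=|h|+|\sigma|$. Both $N/N'$ and $N'/N$ are at most $2M$. So the first two factors have modulus at most one, and their exponents are quadratic polynomials in $\beta,\overline\beta$ with coefficients $O(RM^A)$. The Gaussian measure in the integral has moments $O(R^A)$ up to order $A$. The function $\Psi$ is supported in $|v|\le R^2$. By partial integration in $u$ and $t$, its derivatives of order at most $J$ are $O_j(R^A\|\psi\|_{J+j+1}M^{-j})$. The bound for ${\mathcal S}(W)$ follows.
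\end{proof}

\section{Functions invariant under the norm one group}

\subsection{Preliminaries}

We give ${\mathcal U}$ its Haar probability measure. For $\beta\in K$ let $o(\beta)$ be its order in $K/{\mathfrak d}^{-1}$. Part (2) of the next lemma is a count of the kind made in \cite{KR}, and (3) is Kloosterman's classical argument.

\begin{stmt}{Lemma 5.1.1}
Let $d$ be a positive integer.

{\rm(1)} If ${\mathfrak a}$ is an ideal of $\OO$ with ${\mathfrak a}\cap{\bf Z}=d{\bf Z}$, then $\omega\equiv1\bmod{\mathfrak a}$ has probability $O(d^{-1+\varepsilon})$. Thus an element of order $d$ in a torsion $\OO$-module has a ${\mathcal U}$-orbit of size $\gg d^{1-\varepsilon}$.

{\rm(2)} The congruence $\omega_1+\omega_2\equiv\omega_3+\omega_4\bmod d$ has probability $O(d^{-2+\varepsilon})$.

{\rm(3)} We have $\int_{\mathcal U}\e({\rm Tr}_{K/{\bf Q}}(\omega\beta))d\omega\ll o(\beta)^{-1/5}$.
\end{stmt}

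\begin{proof}
For (1) and (2) we may take $d=p^v$, since a constant loss at each prime is absorbed in $d^\varepsilon$. The image of ${\mathcal U}$ modulo $p^j$ has order $\gg p^j$; for $p\nmid D$ the order is $p^{j-1}(p-\chi(p))$. The conjugate of $\omega-1$ is $-(\omega-1)/\omega$. So $\omega-1$ has the same valuation at all primes above $p$. Denote it by $\ord(\omega-1)$, normalized by $\ord(p)=1$. Then $\ord(\omega-1)\ge j$ has probability $O(p^{-j})$, which gives (1).

As $-1\in{\mathcal U}$, we may write the congruence in (2) as $\omega_1+\omega_2+\omega_3\equiv\omega_4$. Taking norms gives
$$(\omega_1+\omega_2)(\omega_2+\omega_3)(\omega_3+\omega_1)\equiv0\bmod p^v.$$
One of these factors has valuation at most $\ord(2)$, since their alternating sum is $2\omega_1$. The valuations of any two of them are independent. Hence this condition has probability $O((v+1)p^{-v})$. The condition on $\omega_4$ then has probability $O(p^{-v})$.

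For (3) put $d=o(\beta)$. By orthogonality and (2), the fourth powers of the moduli of the integrals for all $\beta'\in d^{-1}{\mathfrak d}^{-1}/{\mathfrak d}^{-1}$ have sum $O(d^\varepsilon)$. The integral is constant on the orbit of $\beta$, and we apply (1).
\end{proof}

For $\xi=\binom\zeta\eta\in L^2$ put $q(\xi)={\rm Tr}_{K/{\bf Q}}(\sqrt{-D}\,\zeta^*\eta)\in{\bf Z}$.

\begin{stmt}{Lemma 5.1.2}
Let $g$ be a ${\mathcal U}$-invariant function on ${\mathcal D}_N$.

{\rm(1)} If $q(\xi)\ne0$, then ${\mathcal A}^*(g,\xi)\ll(|q(\xi)|/N)^{1/5}\|g\|^2$.

{\rm(2)} If $\eta=0$, then ${\mathcal A}^*(g,\xi)\ll\sum_{b\in{\mathcal D}_N}|g(b)|^2o(\zeta^*b/N)^{-1/5}$.
\end{stmt}

\begin{proof}
Multiplication of $\xi$ by an element prime to $ND$ changes neither $d=N/\gcd(N,q(\xi))$ nor $o(\zeta^*b/N)$. So it suffices to bound ${\mathcal A}(g,\xi)$ in terms of these numbers. By invariance, ${\mathcal A}(g,\xi)=\langle\Theta g,g\rangle$ with $\Theta=\int_{\mathcal U}U(\omega\xi)d\omega$. Thus (2) follows from Lemma 5.1.1 (3).

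For (1) we follow \cite{KR}. We have $U(\xi)U(\xi')=\e((\zeta',\eta)/N)U(\xi+\xi')$. Write $\OO={\bf Z}+{\bf Z}\iota$ with $\iota-\overline\iota=\sqrt{-D}$. The commutator of $U(\xi)$ and $U(\iota\xi)$ is $\e(-q(\xi)/N)$, a root of unity of order $d$. Hence every irreducible subspace for these two operators has dimension $d$. On it, $U(\alpha\xi)$ has trace zero for $\alpha\in\OO\setminus d\OO$. Such a subspace is stable under $\Theta$, and there $\tr(\Theta^*\Theta)^2\ll d\cdot d^{-2+\varepsilon}$ by Lemma 5.1.1 (2). Therefore $\|\Theta\|\ll d^{-1/5}$.
\end{proof}

\subsection{Correlation of two different indices}

\begin{stmt}{Proposition 5.2.1}
Let $g$ and $g'$ be ${\mathcal U}$-invariant functions on ${\mathcal D}_N$ and ${\mathcal D}_{N'}$, where $h=N'-N\ne0$. Put $\Sigma=\Sigma(g,g';\sigma,W)$ and $M=|h|+|\sigma|$.

{\rm(1)} We have $\Sigma\ll M^A{\mathcal S}(W)\|g\|\|g'\|$.

{\rm(2)} If $P\ge(\log NN')^2$, then
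$$|\Sigma|^2\ll M^A{\mathcal S}(W)^2\|g\|^2\Bigl(P^{-1/2}\|g'\|^2+\sum_{\substack{\xi\in L^2\\0<|\xi|\le P^4}}{\mathcal A}^*(g',\xi)\Bigr).$$
\end{stmt}

\begin{proof}
We have $\Sigma=\langle g,G\rangle$, where $G$ is the function on ${\mathcal D}_N$ given by
$$G(b)=\sum_{b_1\in b+N\OO^r}g'(b_1+\sigma)\overline{W(b_1/N)}.$$
Let $\varpi\in\OO$ be prime to $NN'D\overline\varpi$. Then $\overline\varpi/\varpi$ acts on ${\mathcal D}_N$ and ${\mathcal D}_{N'}$ as an element of ${\mathcal U}$. We first estimate
\begin{align*}
C(\varpi)&=\sum_{b\in{\mathcal D}_N}G(\varpi b)\overline{G(\overline\varpi b)}\\
&=\sum_{\eta\in\OO^r}\ \sum_{\substack{b_1,b_2\in L\\\overline\varpi b_1-\varpi b_2=N\eta}}g'(b_1+\sigma)\overline{g'(b_2+\sigma)}\;\overline{W(b_1/N)}W(b_2/N).
\end{align*}
For each $\eta$ fix one solution $(b_1,b_2)$. The solutions are then $(b_1+\varpi z,b_2+\overline\varpi z)$ with $z\in L$. Their weight is $V_\eta(z/N)$, where
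$$V_\eta(\beta)=\overline{W(b_1/N+\varpi\beta)}\,W(b_2/N+\overline\varpi\beta).$$
The lengths of the two arguments have sum at least $|\eta/\varpi|$. By partial integration, the Fourier transform therefore satisfies
$$\widehat V_\eta(\zeta)\ll{\mathcal S}(W)^2|\varpi|^{-2r}(1+|\eta/\varpi|)^{-J}(1+|\zeta/\varpi|)^{-J}.$$
Apply Poisson summation to $z$ in each class modulo $N'\OO^r$. The term of $\eta$ becomes a constant times
$$\Bigl(\frac N{N'}\Bigr)^{2r}\sum_{\zeta\in L}\widehat V_\eta\Bigl(\frac{N\zeta}{N'}\Bigr)\sum_{z\in{\mathcal D}_{N'}}g'(b_1+\sigma+\varpi z)\overline{g'(b_2+\sigma+\overline\varpi z)}\,\e\Bigl(\frac{(\zeta,z)}{N'}\Bigr).$$
Put $a=b_2+\sigma+\overline\varpi z$. Since $N\equiv-h\bmod N'$, we have in ${\mathcal D}_{N'}$
$$(\overline\varpi/\varpi)(b_1+\sigma+\varpi z)=a+\varpi^{-1}\eta',\qquad\eta'=(\overline\varpi-\varpi)\sigma-h\eta.$$
By the invariance of $g'$, the sum over $z$ has modulus $|{\mathcal A}(g',\varpi^{-1}\xi)|$. Here $\xi=\binom\zeta{\eta'}$, and the inverse is taken modulo $N'D$. Thus
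\begin{equation}\label{C}
C(\varpi)\ll\frac{M^A{\mathcal S}(W)^2}{|\varpi|^{2r}}\sum_{\eta\in\OO^r}\sum_{\zeta\in L}\frac{{\mathcal A}^*(g',\xi)}{(1+|\eta/\varpi|)^J(1+|\zeta/\varpi|)^J}.
\end{equation}
For $\varpi=1$ this gives $\|G\|^2\ll M^A{\mathcal S}(W)^2\|g'\|^2$, which proves (1). It also proves (2) when $M>P$, after increasing $A$.

Let $M\le P$ and $P\le|\varpi|\le2P$. Apart from the factor $M^A{\mathcal S}(W)^2$, the terms of \eqref{C} with $\max(|\eta|,|\zeta|)>P^2$ contribute $O(P^{4r-J}\|g'\|^2)$. For the other terms $|\xi|\le P^4$. Since $h\ne0$, the map $(\eta,\zeta)\mapsto\xi$ is injective. In particular $\xi=0$ occurs at most once, and contributes $O(P^{-2r}\|g'\|^2)$. Hence
\begin{equation}\label{C2}
C(\varpi)\ll M^A{\mathcal S}(W)^2\Bigl(P^{-1}\|g'\|^2+\sum_{0<|\xi|\le P^4}{\mathcal A}^*(g',\xi)\Bigr).
\end{equation}

There are $\gg P/\log P$ primes in $[P,2P]$ which split completely in the Hilbert class field of $K$. So we can find $I\ge P^{1/2}$ distinct primes $p_i=\varpi_i\overline\varpi_i$ in this interval which do not divide $NN'D$. Put $G_i(b)=G(\varpi_i\overline\varpi_i^{-1}b)$. By the invariance of $g$ we have $\Sigma=\langle g,I^{-1}\sum_iG_i\rangle$. Therefore
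$$|\Sigma|^2\le\|g\|^2\Bigl(I^{-1}\|G\|^2+I^{-2}\sum_{i\ne j}|C(\varpi_i\overline\varpi_j)|\Bigr),$$
and (2) follows from \eqref{C2}.
\end{proof}

\subsection{Non-concentration of the Fourier coefficients}

From here until the end of the proof of Theorem 2.1 we assume that
\begin{equation}\label{hyp}
\len(F)\ll\kappa^{m-1-\theta}\qquad\text{for a fixed }0<\theta\le1.
\end{equation}
This holds with $\theta=1$ if $F$ is a single lift, and for every $F$ if $m\ge3$. For $m=2$ it is the assumption of Theorem 2.1 (3).

\begin{stmt}{Proposition 5.3.1}
Let $u,v\in\OO^m$ be non-zero with $|u|,|v|\le R$. Then
$$\sum_{T\in{\mathcal T}_R,\ u^*Tv=0}\mm(T)\ll R^A\kappa^{-c\theta}.$$
\end{stmt}

\begin{proof}
By Lemma 3.4 we may assume $R\le\kappa$. Put $z_0={}^t(0,\dots,0,1)$. The group $SL_m(\OO)$ is Zariski dense in the real algebraic group $SL_m({\bf C})$. So we can fix a finite set ${\mathcal V}\subset SL_m(\OO)z_0$ on which no non-zero polynomial in $(z,\overline z)$ of degree at most $5$ vanishes identically. Let $E$ be a parameter. We call $z\in{\mathcal V}$ good for $T$ if $(z^*Tu)(z^*Tv)\ne0$ and $z^*Tu/T[z]$ has order greater than $E$ in $K/\OO$.

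First consider the $T$ in the sum for which a given $z$ is good. After a fixed change of basis in $SL_m(\OO)$, which multiplies $R$ by a constant, we may assume $z=z_0$. Write $T=T(N,b,B)$, and let $u_1,v_1$ consist of the first $r$ entries of $u,v$. We group the $T$ according to $N$, $B$ and the ${\mathcal U}$-orbit ${\mathfrak o}$ of $b$ in ${\mathcal D}_N$. The equation $u^*Tv=0$ reads
$$\overline{(z_0^*Tu)}\,(z_0^*Tv)=-Nu_1^*Bv_1.$$
The two factors are non-zero elements of ${\mathfrak d}^{-1}$ of size at most $\kappa^A$. By the divisor bound, $z_0^*Tu$ takes $O(\kappa^\varepsilon)$ values in one group.

Each such value determines $b^*u_1/N$ in $K/\OO$. The map $b\mapsto b^*u_1/N$ on ${\mathfrak o}$ has fibres of equal size, and by Lemma 5.1.1 (1) its image has $\gg E^{1/2}$ elements. Since $N\ge\kappa/R$, a class in ${\mathcal D}_N$ has $O(R^A)$ representatives with $|b|\le\kappa R$. So the group has $O(R^A\kappa^\varepsilon E^{-1/2}\#{\mathfrak o})$ members.

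On the other hand, represent each element of ${\mathfrak o}$ by some $b'$ with $|b'|\ll N$. The $\#{\mathfrak o}$ matrices
$$T(N,b',B)=T\bigl[\smat{1_r}{0}{(b'-b)^*/N}{1}\bigr]$$
lie in ${\mathcal T}_{R^A}$, and by Lemma 4.1 they have the same mass as every member of the group. Different groups give different matrices. By Lemma 3.4, the $T$ having a good vector contribute $O(R^A\kappa^\varepsilon E^{-1/2})$.

Next let $T$ have no good vector. Consider the linear equations
$$z^*T'u=\beta_zT'[z],\qquad\beta_z=z^*Tu/T[z],$$
in $T'\in\Her_m(K)$, for those $z\in{\mathcal V}$ with $(z^*Tu)(z^*Tv)\ne0$. Each $\beta_z$ has denominator at most $E$ and size $O(R^3)$. For a solution $T'$, the polynomial
$$(z^*Tu)(z^*Tv)\bigl(T[z]\,z^*T'u-T'[z]\,z^*Tu\bigr)$$
vanishes on ${\mathcal V}$, hence identically. The first two factors are non-zero linear forms. Moreover $T[z]$ is irreducible, being a quadratic form of rank $2m\ge4$ in $(z,\overline z)$. Thus $T[z]$ divides $T'[z]$, and the solution space is ${\bf Q}T$.

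By Cramer's rule, $T$ is an integral multiple of some $T_0\in\Lambda$ with $|T_0|\le(RE)^A$. There are $O((RE)^A\kappa)$ such matrices in ${\mathcal T}_R$. By Lemma 3.3 each has mass $O(\len(F)R^A\kappa^{-m+\varepsilon})$. By \eqref{hyp} they contribute $O((RE)^A\kappa^{-\theta+\varepsilon})$. Taking for $E$ a small power of $\kappa^\theta$ proves the assertion.
\end{proof}

\begin{stmt}{Proposition 5.3.2}
For $\xi\in L^2$ with $0<|\xi|\le R$ we have
$$\sum_N\int_{\Delta_R}{\mathcal A}^*(g_{N,w},\xi)\,dw\ll R^A\kappa^{-c\theta}.$$
\end{stmt}

\begin{proof}
If $q(\xi)\ne0$, this follows from Lemmas 5.1.2 (1) and 4.2.

Let $q(\xi)=0$, and write $2D\xi=\xi_1+\sqrt{-D}\,\xi_2$ with $\xi_i\in{\bf Z}^{2r}$. Then $\xi_1$ and $\xi_2$ are orthogonal for the standard symplectic form. An integral vector can be moved to the first coordinate axis by an element of $Sp_{2r}({\bf Z})$ of polynomially bounded size: use $SL_2({\bf Z})$ in each hyperbolic plane, and then $r-1$ copies of $SL_2({\bf Z})$ in $GL_r({\bf Z})$. We do this for a non-zero $\xi_i$. Then we do the same in $Sp_{2r-2}({\bf Z})$ for the component of the other vector in the remaining hyperbolic planes. We obtain $S$ with $|S|\le R^A$ such that the last $r$ entries of $S\xi$ vanish. Now $S\Delta_R\subset\Delta_{R^A}$, and $S$ preserves $dw$. By Lemma 4.3 we may therefore assume $\xi=\binom\zeta0$.

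We apply Lemmas 5.1.2 (2) and 4.2. The pairs $(N,b)$ with $o(\zeta^*b/N)>E$ contribute $O(R^AE^{-1/5})$. It remains to bound the mass of the $T=T(N,b,B)\in{\mathcal T}_{R^A}$ for which $\beta=\zeta^*b/N$ has $o(\beta)\le E$. As $|\beta|\le R^A$, there are at most $(RE)^A$ possible $\beta$. For each of them $u^*Tz_0=0$, where
$$u=o(\beta)\sqrt{-D}\binom{\zeta}{-\overline\beta}\in\OO^m\setminus\{0\}.$$
By Proposition 5.3.1 the mass in question is $O((RE)^A\kappa^{-c\theta})$. We again take for $E$ a small power of $\kappa^\theta$.
\end{proof}

\section{Proof of the main theorems}

We regard the elements of ${\mathfrak g}=\mathfrak{su}(m,m)$ as vector fields on ${\mathfrak H}_m$.

\begin{stmt}{Theorem 6.1}
Assume \eqref{hyp}. For $\Xi\in{\mathfrak g}$ and a smooth function $\psi$ supported in $\Omega_R$,
$$\int_{{\mathfrak H}_m}\Xi\psi\,d\mu_F\ll|\Xi|R^A\|\psi\|_A\kappa^{-c\theta}.$$
\end{stmt}

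\begin{proof}
Since $\mu_F(\Omega_R)\le R^A$, we may assume $R\le\kappa$. First let $\Xi=\partial/\partial t$, and fix $h$ and $\sigma$ in Proposition 4.4. We apply Proposition 5.2.1 (1) if $\max(N,N+h)>\kappa R^A$. Otherwise we apply Proposition 5.2.1 (2), with $P$ a positive power of $\kappa$. Then we use the Cauchy--Schwarz inequality in $(N,w)$, Lemma 4.2 and Proposition 5.3.2. The term of $(h,\sigma)$ is
$$\ll_jR^A\|\psi\|_{A+j}(|h|+|\sigma|)^{A-j}\bigl(\kappa^{-2}+P^{-1/2}+P^A\kappa^{-c\theta}\bigr)^{1/2}.$$
Take $j$ so large that the sum over $(h,\sigma)$ converges, and let $P$ be a small power of $\kappa^\theta$. This proves the assertion for $\partial/\partial t$.

As $\mu_F$ is $\varGamma$-invariant, it also holds for each fixed $\varGamma$-conjugate of $\partial/\partial t$. The Lie algebra ${\mathfrak g}$ is simple, and $\varGamma\cap SU(m,m)$ is Zariski dense in $SU(m,m)$ by Borel's density theorem. Hence finitely many such conjugates span ${\mathfrak g}$.
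\end{proof}

\noindent{\bf Proof of Theorem 2.1.}
By polarization, it suffices to prove
\begin{equation}\label{goal}
\langle F,F\rangle_\varphi=\av(\varphi)+O(\|\varphi\|_*\kappa^{-c\theta})
\end{equation}
for $F$ of norm one satisfying \eqref{hyp}. After subtracting a constant we may assume $|\varphi|\le\|\varphi\|_*$.

Let $\psi\ge0$ be a smooth function of ${\rm dist}(Z,{\bf i})$, supported in the ball of radius $H^{-1}$, with $\int\psi\,d\mu=1$ and $\|\psi\|_j\ll_jH^{2m^2+j}$. Put
$$\Phi(Z)=\int_{{\mathfrak H}_m}\psi(g_Z^{-1}\langle Z'\rangle)\,d\mu_F(Z').$$
The kernel depends only on ${\rm dist}(Z,Z')$. So $\Phi$ is a non-negative function on ${\mathcal X}$, and unfolding gives
\begin{equation}\label{sm}
\int_{\mathcal X}\Phi\,d\mu=1,\qquad\int_{\mathcal X}\varphi\Phi\,d\mu=\langle F,F\rangle_\varphi+O(\|\varphi\|_*H^{-1}).
\end{equation}
Since $\log\det Y$ is Lipschitz, unfolding and Proposition 3.5 also give $\int_{{\mathcal X}(H)}\Phi\,d\mu\ll\kappa^\varepsilon H^{-1}$.

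Let $Z\in\Omega_{H^2}$, and differentiate $\Phi$ along the straight segment from ${\bf i}$ to $Z$. The derivative at $Z_1$ is $\int\Xi\psi_1\,d\mu_F$, where $\psi_1=\psi\circ g_{Z_1}^{-1}$ and $\Xi\in{\mathfrak g}$ has norm at most $H^A$. The function $\psi_1$ is supported in $\Omega_{H^A}$, and its derivatives of any fixed order are bounded by a power of $H$. Theorem 6.1 yields
$$\Phi(Z)=\Phi({\bf i})+O(H^A\kappa^{-c\theta}).$$
Take for $H$ a small power of $\kappa^\theta$, so that this error is $O(H^{-1})$. By Proposition 3.5 the estimate holds everywhere outside ${\mathcal X}(H)$. The first identity of \eqref{sm} then shows that $\Phi({\bf i})=\mu({\mathcal X})^{-1}+O(\kappa^\varepsilon H^{-1})$. Hence
$$\int_{\mathcal X}|\Phi-\mu({\mathcal X})^{-1}|\,d\mu\ll\kappa^\varepsilon H^{-1}.$$
Now \eqref{goal} follows from the second identity of \eqref{sm}. \qed

\bigskip
\noindent{\bf Proof of Theorem 2.2.}
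In degree two the lift is the Maass lift (cf.\ \cite{Ik}, \cite{Kr}). For $j$ prime to $D$ the Maass relation reads
\begin{equation}\label{maass}
\lambda_f(j1_2)=j\,\lambda_f(1_2)\sum_{d\mid j}b_f(d^2)/d.
\end{equation}
By \eqref{mon}, $|\lambda_f(1_2)|=|\sum_{a\mid D}c(1_2,a)b_f(a^2)|$, and $c(1_2,D)=1$. Since $\chi$ is primitive, ${\mathcal N}_k$ is an orthogonal basis of ${\mathfrak S}_l(\varGamma_0(D),\chi)$. For fixed $a,a'$, Petersson's formula \cite[Chapter 3]{Iw} gives
$$\sum_{f\in{\mathcal N}_k}\frac{b_f(a)\overline{b_f(a')}}{L(1,f,\Ad)}=C_D\,\kappa\,(\delta_{aa'}+o(1)),\qquad C_D>0.$$
Together with Lemma 3.2, this shows that $V=\sum_{f\in{\mathcal N}'_k}\rho_f^2|\lambda_f(1_2)|^2\gg\kappa$. We define $F_\kappa$ by $z_f=V^{-1/2}\rho_f\overline{\lambda_f(1_2)}$.

Let $\sigma_0$ be the divisor function, and put $\epsilon(j)=\sum_{1<d\mid j}\sigma_0(d^2)/d$. If $j$ is prime to $D$ and $\epsilon(j)\le1/2$, the sum in \eqref{maass} has real part at least $1/2$. Then \eqref{mass} gives
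$$\mm(j1_2)\ge\kappa^{-4}Vj^2/4.$$
Fix a large integer $d_0\ge D$. The mean of $\epsilon(j)$ over the $j\equiv1\bmod d_0!$ in $[\kappa,2\kappa]$ is at most $\sum_{d>d_0}\sigma_0(d^2)d^{-2}+o(1)<1/4$. So at least half of these $j$ satisfy $\epsilon(j)\le1/2$, and
$$\sum_{\kappa\le j\le2\kappa}\mm(j1_2)\gg1.$$

As shown in the proof of Lemma 3.4, ${\bf P}_{j1_2}$ concentrates at $Y=\kappa(4\pi j)^{-1}1_2$. Let ${\mathcal Z}$ be the image in ${\mathcal X}$ of
$$\{X+\sqrt{-1}\,y1_2\mid X\in\overline{\mathcal C},\ (8\pi)^{-1}\le y\le(4\pi)^{-1}\}.$$
It is compact and has volume zero. By \eqref{pars} there is $c_0>0$ such that every neighbourhood of ${\mathcal Z}$ has $\mu_{F_\kappa}$-measure at least $c_0$ for all large $\kappa$. It remains to take a bounded Lipschitz function $\varphi\ge0$ which equals $1$ near ${\mathcal Z}$ and has $\av(\varphi)<c_0$. \qed

\end{document}
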